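\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}

\title{Behrend-Type Bounds for Colorings Without Symmetrically Colored Arithmetic Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For even $k$, a $k$-term arithmetic progression ($k$-AP) is \emph{symmetrically colored} if its sequence of colors is a palindrome. Shi and Dong showed that $O_k(N^{4/k^2})$ colors suffice to avoid such progressions in $[N]$. We show that $\exp\bigl((\log N)^{1/2+o(1)}\bigr)$ colors suffice for every even $k\ge6$, and that $\exp\bigl((\log N)^{2/3+o(1)}\bigr)$ colors suffice for $k=4$. The same bounds hold in every cyclic group $\Z/N\Z$. The construction uses random balls in a torus to pass information from one term of a progression to another, and repeats this to find a frequency that detects the common difference. We deduce $h(N)\le\exp\bigl((\log N)^{2/3+o(1)}\bigr)$ in Erd\H{o}s Problem~160. We also obtain $U^{k-2}$-uniform sets of density $\alpha$ whose $k$-AP density is at most $\exp\bigl(-(\log\frac1\alpha)^{2-o(1)}\bigr)$ for even $k\ge6$, and at most $\exp\bigl(-(\log\frac1\alpha)^{3/2-o(1)}\bigr)$ for $k=4$.
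\end{abstract}

\section{Introduction}

Let $k\ge4$ be even. A $k$-AP
\[
x,\quad x+r,\quad\ldots,\quad x+(k-1)r
\]
is \emph{nontrivial} when $r\ne0$. It is \emph{symmetrically colored} by $c$ when $c(x+ir)=c(x+(k-1-i)r)$ for all $0\le i<k$. Deng, Tidor, and Zhao~\cite{DTZ} conjectured that $[N]$ can be colored with $N^{o(1)}$ colors so that no nontrivial $k$-AP is symmetrically colored, and they proved the bound $O(N^{\log_{22}3})$. Using field norms, Shi and Dong~\cite{SD} colored $\Z/p^{k^2/4}\Z$ with $O_k(p)$ colors for primes $p>k$, which gives $O_k(N^{4/k^2})$ colors for $[N]$. These are the best upper bounds we know of in the literature.

Each color class of such a coloring is free of nontrivial $k$-APs. The bound in Szemer\'edi's theorem from the recent preprint~\cite{OpenAI} therefore forces at least $\exp((\log N)^{\varepsilon_k})$ colors for large $N$, with some $\varepsilon_k>0$. The natural benchmark from above is the bound $\exp(O(\sqrt{\log N}))$ that Behrend's construction~\cite{Behrend} gives for avoiding monochromatic progressions. Our main result attains Behrend's exponent for all even $k\ge6$. Put
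\[
\gamma_4:=\frac23\;,\qquad \gamma_k:=\frac12\quad(k=6,8,10,\ldots)\;.
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every even $k\ge4$ and every $N\ge16$, both $\Z/N\Z$ and $[N]$ have a coloring with at most
\[
\exp\bigl(C(\log N)^{\gamma_k}(\log\log N)^5\bigr)
\]
colors in which no nontrivial $k$-AP is symmetrically colored.
\end{theorem}

The applications in~\cite{SD} improve accordingly. Erd\H{o}s Problem~160~\cite{Erdos160} asks for the least number $h(N)$ of colors needed to color $[N]$ so that each nontrivial $4$-AP receives three or more colors. The bound in~\cite{SD} is $h(N)\le N^{1/4+o(1)}$.

\begin{corollary}[Erd\H{o}s Problem~160]\label{cor:erdos}
For $N\ge16$,
\[
h(N)\le\exp\bigl(O((\log N)^{2/3}(\log\log N)^5)\bigr)\;.
\]
\end{corollary}

Next, let $\rho_k(\alpha)$ be the least asymptotic $k$-AP density of $U^{k-2}$-uniform sets of density $\alpha$, as in~\cite[Definition~1.11]{DTZ}. Ruzsa~\cite[Problem~3.2]{CrootLev} asked if $\rho_4(\alpha)$ is superpolynomially small. For even $k$, the upper bounds in~\cite{DTZ,SD} are fixed powers of $\alpha$. For odd $k\ge5$, it is shown in~\cite{DTZ} that $\rho_k(\alpha)\le\exp(-c_k(\log\frac1\alpha)^2)$. We obtain the same exponent $2$, up to $o(1)$, for even $k\ge6$.

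\begin{corollary}[Uniform sets with few progressions]\label{cor:rho}
As $\alpha\to0$,
\[
\rho_4(\alpha)\le\exp\Bigl(-\bigl(\log\tfrac1\alpha\bigr)^{3/2-o(1)}\Bigr)\;,
\qquad
\rho_k(\alpha)\le\exp\Bigl(-\bigl(\log\tfrac1\alpha\bigr)^{2-o(1)}\Bigr)
\]
for each fixed even $k\ge6$.
\end{corollary}

Besides Behrend's use of squared norms, the proof builds on an idea of Alon, Moitra, and Sudakov~\cite{AMS} and of Pach and Tomon~\cite{PT}: two equally colored terms of a progression can force another term into a small exceptional set. Pach and Tomon leave that set uncolored. We use one exceptional set for each possible label, and the equally colored pair forces another term into the set belonging to its own label. Every integer lies in few of these sets, so that term knows the label up to a short list. Sections~\ref{sec:six} and~\ref{sec:four} construct the lists. In Section~\ref{sec:doubling} we take the labels to be squared norms and use the lists repeatedly, until some term can separate itself from its mirror image with few colors.

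\section{From $k$-APs to parabolas}\label{sec:setup}

The middle six terms of a symmetrically colored $k$-AP with $k\ge6$ are symmetrically colored. So we take $k\in\{4,6\}$, and we may assume that $N$ is large. We work in $[N]$ and pass to $\Z/N\Z$ at the end. Set
\[
n:=\lceil\log N\rceil\;,\qquad \ell:=\lceil\log n\rceil\;,\qquad \omega:=n^{-3\ell}\;.
\]
Logarithms are natural and implied constants are absolute. The \emph{cost} of a coloring is the logarithm of its number of colors, so costs add under products. We index the terms of a $k$-AP as
\[
x_t\qquad(t=\pm1,\pm3,\ldots,\pm(k-1))\;,\qquad x_{t+2}=x_t+r\;.
\]
Thus the mirror image of $x_s$ is $x_{-s}$, and $x_s-x_{-s}=sr$.

Let $2\le d\le n$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the Euclidean distance to the integer lattice, which gives a metric on $\T^d=\R^d/\Z^d$. A \emph{frequency} is a vector $\theta\in\R^d$, and it sends an integer $x$ to $\theta x\in\T^d$. We call $\theta$ \emph{active} on a $k$-AP if
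\[
\omega<\|\theta r\|\le2\omega\;.
\]

Given a \emph{curvature} $a\ge1$, put $\lambda:=4a/\omega^2$ and define the \emph{height} of $z\in\T^d$ at $y\in\T^d$ by
\[
F_z(y):=\lambda\|y-z\|^2-d/2\;.
\]
The points of height at most $0$ at $y$ form a ball of radius $\omega\sqrt{d/(8a)}=o(1)$. Whenever a curvature is fixed, we normalize volume so that this ball has volume $1$. Then
\begin{equation}\label{eq:volume}
\operatorname{vol}\{z:F_z(y)\le u\}\le\max(1+2u/d,0)^{d/2}\le e^u\qquad(u\in\R)\;.
\end{equation}
The first inequality is an equality when the ball in question has radius less than $1/2$.

\begin{lemma}\label{lem:parabola}
Suppose that $\theta$ is active and $\|\theta x_s-z\|\le1/8$ for some $s$. Then $\|\theta x_t-z\|\le1/4$ for all $t$, and
\[
F_z(\theta x_t)=\beta_0+\beta t+\tau t^2\;,\qquad \tau=\lambda\|\theta r\|^2/4\in(a,4a]\;,
\]
for some real numbers $\beta_0,\beta$.
\end{lemma}

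\begin{proof}
Let $g$ and $v$ be the shortest representatives of $\theta x_s-z$ and $\theta r$. The vector $g+(t-s)v/2$ represents $\theta x_t-z$ and has length at most $1/8+10\omega\le1/4$. Hence it is the shortest representative, and we expand its squared length.
\end{proof}

We will use the Chernoff bound in the form
\begin{equation}\label{eq:chernoff}
\Pr(X\ge M)\le2^{-M}\qquad(M\ge6\,\mathbb EX)\;,
\end{equation}
where $X$ is a Poisson variable or a sum of independent indicators.

In the next two sections we fix a frequency $\theta\in\R^d$ and an arbitrary \emph{labeling} $\kappa:[N]\to\cK$, where $|\cK|\le e^p$ for an integer $p\ge\ell$. Given lists $\cL(x)\subseteq\cK$ for $x\in[N]$, we say that a $k$-AP is \emph{reported} if
\[
\kappa(x_s)=\kappa(x_{-s})\in\cL(x_t)\qquad\text{for some $s,t$ with $|s|\ne|t|$}\;.
\]

\section{The list construction for $6$-APs}\label{sec:six}

Take curvature $10$ and put $M_0:=\lceil e^{4010}\rceil$. A \emph{sample} is a Poisson process of intensity $1$ on $\T^d$ whose points carry independent uniform \emph{tags} from $[M_0^3]$. A point $y\in\T^d$ is \emph{regular} for the sample if
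\begin{enumerate}
\item[(i)] the least height at $y$ of a sample point lies in $[-10,10]$, and
\item[(ii)] at most $M_0$ sample points have height at most $4000$ at $y$, and their tags are distinct.
\end{enumerate}
By~\eqref{eq:volume}, a height below $-10$ occurs with probability at most $e^{-10}$. The points of height at most $10$ fill volume $(1+20/d)^{d/2}\ge11$, so the sample misses them with probability at most $e^{-11}$. By Markov's inequality and a union bound over pairs, (ii) fails with probability at most $e^{-10}+1/M_0$. Altogether,
\begin{equation}\label{eq:regular}
\Pr(y\text{ is not regular})\le e^{-8}\;.
\end{equation}
The \emph{signature} of a regular point $y$ is the set of pairs $(\operatorname{tag}(z),\lfloor F_z(y)\rfloor)$, where $z$ runs over the sample points with $F_z(y)\le4000$. The number of possible signatures is an absolute constant, independent of $d$.

\begin{lemma}\label{lem:signature}
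Let $\theta$ be active on a $6$-AP, and let $s\in\{1,3,5\}$. If $\theta x_1$, $\theta x_3$, $\theta x_5$, and $\theta x_{-s}$ are regular, then $\theta x_s$ and $\theta x_{-s}$ have different signatures.
\end{lemma}

\begin{proof}
Let $z$ be a sample point of least height at $\theta x_3$. By Lemma~\ref{lem:parabola}, $f(t):=F_z(\theta x_t)$ equals $\beta_0+\beta t+\tau t^2$ with $10<\tau\le40$. Regularity gives $f(3)\le10$ and $f(1),f(5)\ge-10$. Therefore
\[
2\beta+8\tau=f(3)-f(1)\le20\;,\qquad 2\beta+16\tau=f(5)-f(3)\ge-20\;,
\]
and so $-330\le\beta\le-30$. For every index $t$ it follows that
\[
f(t)=f(3)+\beta(t-3)+\tau(t^2-9)\le10+330\cdot8+40\cdot16<4000\;.
\]
Thus $z$ contributes to both signatures, and in each it is the only contributor with its tag. Since $|f(s)-f(-s)|=2s|\beta|\ge60$, the signatures differ.
\end{proof}

\begin{lemma}[lists for $6$-APs]\label{lem:six}
There are a coloring $c$ of $[N]$ of cost $O(p)$ and lists of size at most $12n$ with the following property. If $\theta$ is active on a $6$-AP and $c(x_s)=c(x_{-s})$ for some $s$, then the $6$-AP is reported.
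\end{lemma}

\begin{proof}
For each label in $\cK$, take $2n$ \emph{batches} of $p$ samples each, with all samples independent. Call $x\in[N]$ \emph{exceptional} for a batch if $\theta x$ fails to be regular for at least $p/4$ of its samples. By~\eqref{eq:regular}, this has probability at most $2^pe^{-2p}\le e^{-p}$.

A given $x$ is exceptional for all $2n$ batches with label $\kappa(x)$ with probability at most $e^{-2n}$. The expected total number of batches for which it is exceptional is at most $2n$, so by~\eqref{eq:chernoff} this number exceeds $12n$ with probability at most $2^{-12n}$. As $N\le e^n$, we can fix the samples so that neither event occurs for any $x$.

Let $\cL(x)$ consist of the labels of the batches for which $x$ is exceptional. For each $x$, choose a batch with label $\kappa(x)$ for which $x$ is not exceptional. The color $c(x)$ records this batch and, for each of its samples, either the signature of $\theta x$ or the fact that $\theta x$ is not regular. The cost is $O(p+\log n)=O(p)$.

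Suppose that $c(x_s)=c(x_{-s})$ with $s>0$. Then $x_s$ and $x_{-s}$ chose the same batch, and in particular have the same label. If none of $x_1,x_3,x_5,x_{-s}$ were exceptional for this batch, then the images of all four would be regular for one of its samples, contradicting Lemma~\ref{lem:signature}. So some $x_t$ with $|t|\ne s$ is exceptional, and $\kappa(x_s)\in\cL(x_t)$.
\end{proof}

\section{The list construction for $4$-APs}\label{sec:four}

Without the term $x_5$ we lose the lower bound on $\beta$ in Lemma~\ref{lem:signature}. We compensate with more expensive colorings, in which each integer chooses one ball containing its image. The hashing step in the following lemma is in the spirit of Linial's color reduction~\cite{Linial}.

\begin{lemma}[choosing centers]\label{lem:centers}
Fix a curvature. For each $x\in[N]$, let $G(x)\subseteq\{z:F_z(\theta x)\le0\}$ be a measurable set of volume at least $1/2$. Then there are a finite set $Z\subset\T^d$, centers $z(x)\in Z\cap G(x)$, and lists $\cL(x)\subseteq\cK$ of size at most $24n$ such that the following hold.
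\begin{enumerate}
\item[(a)] For every $x\in[N]$ and every integer $u\ge0$, at most $24ne^{u+p}$ points $z\in Z$ have $F_z(\theta x)\le u$.
\item[(b)] If $F_{z(x)}(\theta x')\le-p$, then $\kappa(x)\in\cL(x')$.
\item[(c)] For every threshold $W\ge p$ there is a coloring of cost $O(W)$ in which equally colored $x,x'$ satisfy $\kappa(x)=\kappa(x')$, and either $z(x)=z(x')$ or $F_{z(x)}(\theta x')>W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each label take an independent Poisson process of intensity $4n$, and let $Z$ be their union. The process with label $\kappa(x)$ misses $G(x)$ with probability at most $e^{-2n}$. By~\eqref{eq:volume} and~\eqref{eq:chernoff}, the bound in (a) fails for a given $x$ and a given integer $u\ge-p$ with probability at most $2^{-24ne^{u+p}}$. By a union bound we can fix the processes so that none of these events occurs.

Choose $z(x)\in G(x)$ from the process with label $\kappa(x)$. Let $\cL(x)$ consist of the labels whose process has a point of height at most $-p$ at $\theta x$. The case $u=-p$ bounds the size of this list, and (a) and (b) hold.

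For (c), each set $V(x):=\{z\in Z:F_z(\theta x)\le W\}$ has size at most $M:=\lceil24ne^{W+1+p}\rceil$. Take $2n$ independent uniformly random maps $g_j:Z\to[3M]$. Say that $j$ \emph{suits} $x$ if no point of $V(x)$ other than $z(x)$ has the value $g_j(z(x))$ under $g_j$. The probability that no $j$ suits $x$ is at most $3^{-2n}$. So we can fix the maps and choose a suitable $j(x)$ for every $x$. Color $x$ by
\[
\bigl(\kappa(x),\,j(x),\,g_{j(x)}(z(x))\bigr)\;.
\]
This costs $O(W)$. If $x,x'$ have the same color and $z(x)\in V(x')$, then $z(x)=z(x')$, because $j(x')$ suits $x'$.
\end{proof}

\begin{lemma}[lists for $4$-APs]\label{lem:four}
There are colorings $c_0$ and $c$ of $[N]$, of costs $O(p+\sqrt d)$ and $O(p\sqrt d)$ respectively, and lists of size at most $48n$ with the following property. If $\theta$ is active on a $4$-AP, $c_0(x_3)=c_0(x_{-3})$, and $c(x_s)=c(x_{-s})$ for some $s$, then the $4$-AP is reported.
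\end{lemma}

\begin{proof}
Put $W:=\lceil\sqrt d\rceil+p+5$ and $\mu:=2048\sqrt d$. We apply Lemma~\ref{lem:centers} twice.

\emph{Large balls.} First take curvature $p$, so that $\lambda=4p/\omega^2$, and let $G(x)$ be the whole ball. This gives a set $Z$, centers $z(x)$, and lists. Let $c_0$ and $c_1$ be the colorings from part (c) with thresholds $3W$ and $200p\sqrt d$. Below, $F$ and $\lambda$ always refer to this curvature.

\emph{Small balls.} Next take curvature $\mu p$, and denote its heights by $\widetilde F$. The radius $\Delta$ of its balls satisfies $\lambda\Delta^2=d/(2\mu)$. Let $\widetilde G(x)$ be the set of $w$ with $\|w-\theta x\|\le\Delta$ such that
\begin{equation}\label{eq:shadow}
|F_z(w)-F_z(\theta x)|\le\tfrac14\max\bigl(F_z(\theta x),W\bigr)
\qquad\text{for all $z\in Z$ with $\|\theta x-z\|\le\tfrac14$}\;.
\end{equation}
We claim that $\widetilde G(x)$ occupies at least half of this ball.

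Write $w=\theta x+\zeta$, with $\zeta$ uniform in the ball of radius $\Delta$ about $0$. Fix $z$ as in~\eqref{eq:shadow}, let $g$ be the shortest representative of $\theta x-z$, and put $u:=\max(F_z(\theta x),W)\ge\sqrt d$. Then
\[
F_z(w)-F_z(\theta x)=2\lambda\langle g,\zeta\rangle+\lambda|\zeta|^2\;,\qquad
\lambda|\zeta|^2\le\frac u8\;,\qquad
\lambda|g|^2\le u+\frac d2\le2u\sqrt d\;.
\]
We may assume $g\ne0$. A cap of the unit ball at distance $\xi\le1$ from the origin lies in a ball of radius $\sqrt{1-\xi^2}$, so its relative volume is at most $e^{-d\xi^2/2}$. For $\xi>1$ the cap is empty. Taking $\xi=u/(16\lambda|g|\Delta)$ gives
\[
\Pr\Bigl(|2\lambda\langle g,\zeta\rangle|>\frac u8\Bigr)
\le2\exp\Bigl(-\frac{\mu u^2}{256\lambda|g|^2}\Bigr)\le2e^{-4u}\;.
\]
For each integer $j\ge W$, part (a) shows that at most $24ne^{j+1+p}\le e^{3j}$ points $z$ have $j\le u<j+1$. Hence~\eqref{eq:shadow} fails with probability at most $\sum_{j\ge W}2e^{-j}<1/2$, proving the claim.

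Lemma~\ref{lem:centers} now gives centers $w(x)\in\widetilde G(x)$, a second family of lists, and a coloring $c_2$ with threshold $33\mu p$. Let $c:=(c_1,c_2)$, and let $\cL(x)$ be the union of the two lists of $x$. The costs and list sizes are as stated.

\emph{Verification.} Consider a $4$-AP satisfying the hypotheses. Put $z:=z(x_3)$ and $f(t):=F_z(\theta x_t)$. By Lemma~\ref{lem:parabola}, $f$ is a quadratic with leading coefficient $\tau\in(p,4p]$. We know that $f(3)\le0$, and $c_0$ gives $\kappa(x_3)=\kappa(x_{-3})$. If
\begin{equation}\label{eq:same}
z(x_3)=z(x_{-3})\;,
\end{equation}
then also $f(-3)\le0$, and so
\[
f(1)=\tfrac23f(3)+\tfrac13f(-3)-8\tau\le-p\;.
\]
By part (b) we get $\kappa(x_3)\in\cL(x_1)$. Thus~\eqref{eq:same} implies that the $4$-AP is reported.

Suppose first that $c(x_3)=c(x_{-3})$. Since $\sqrt\lambda\,\|3\theta r\|\le12\sqrt p$, the triangle inequality gives
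\[
f(-3)\le\bigl(\sqrt{d/2}+12\sqrt p\bigr)^2-d/2\le200p\sqrt d\;.
\]
The coloring $c_1$ then yields~\eqref{eq:same}.

Suppose next that $c(x_1)=c(x_{-1})$ and $w(x_1)\ne w(x_{-1})$. The quadratic $\tilde f(t):=\widetilde F_{w(x_1)}(\theta x_t)$ has leading coefficient $\mu\tau$ and satisfies $\tilde f(1)\le0$. The coloring $c_2$ gives $\kappa(x_1)=\kappa(x_{-1})$ and $\tilde f(-1)>33\mu p$. Consequently
\[
\tilde f(3)=2\tilde f(1)-\tilde f(-1)+8\mu\tau\le-p\;.
\]
Hence $\kappa(x_1)\in\cL(x_3)$, and the $4$-AP is reported.

Finally, suppose that $w(x_1)=w(x_{-1})$. Put $D:=f(-1)-f(1)$. From $f(1)-D+8\tau=f(3)\le0$ we get $f(1)\le D$ and $f(-1)\le2D$. If $D\ge W$, then applying~\eqref{eq:shadow} to $x_1$ and $x_{-1}$ with their common center gives $D\le\frac14(D+2D)$, which is impossible. So $D<W$, and $f(-3)=f(3)+3D<3W$. The coloring $c_0$ now yields~\eqref{eq:same}.
\end{proof}

\section{The doubling construction}\label{sec:doubling}

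We now choose the labels. They will be squared norms of blocks of coordinates, taken after a slightly redundant linear encoding. The encoding comes from the usual net argument for random matrices.

\begin{lemma}\label{lem:frame}
Let $1\le K\le d/\ell$. There are integer $d'\times d$ matrices $\Phi_1,\ldots,\Phi_K$, with entries in $[n^{2\ell}]$ and $d\le Kd'\le(1+5/\ell)d$, such that every $v\in\R^d$ satisfies $|\Phi_jv|\ge|v|$ for at least $K/\ell$ indices $j$.
\end{lemma}

\begin{proof}
Take $d':=\lceil(1+4/\ell)d/K\rceil$ and $H:=n^{2\ell}$, and choose all entries independently and uniformly from $[H]$. A unit vector $v$ has a coordinate of absolute value at least $d^{-1/2}$. So a random row $\phi$ satisfies $|\langle\phi,v\rangle|\le2$ with probability at most $5d/H$.

Fix a $1/(Hd)$-net of the unit sphere with at most $(3Hd)^d$ points. If the conclusion fails for some unit vector, then a net point $v$ satisfies $|\langle\phi,v\rangle|\le2$ for all rows of more than $(1-1/\ell)K$ of the matrices. These matrices have at least $(1+2/\ell)d$ rows in total. The probability of failure is therefore at most
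\[
2^K(3Hd)^d(5d/H)^{(1+2/\ell)d}\le(150d^3n^{-4})^d<1\;.\qedhere
\]
\end{proof}

\begin{lemma}[squared norm labels]\label{lem:labels}
Let $\Phi_1,\ldots,\Phi_K$ be as in Lemma~\ref{lem:frame}, and let $\theta\in\R^d$. There are a labeling $\kappa:[N]\to\cK$ with $\log|\cK|=O(K\ell^2)$, and sets $S(\kappa_0,x)\subseteq[K]$ for $\kappa_0\in\cK$ and $x\in[N]$, with the following property. If $\theta$ is active on a $k$-AP, $\kappa(x_s)=\kappa(x_{-s})$, and $|t|\ne|s|$, then $S:=S(\kappa(x_s),x_t)$ satisfies
\[
|S|\ge K/\ell\;,\qquad \|\Phi_j\theta r\|\ge\omega^3\quad\text{for all $j\in S$}\;.
\]
\end{lemma}

\begin{proof}
For a shift $\sigma\in\{0,\frac1{4n},\ldots,\frac{4n-1}{4n}\}$, put
\[
q_{j,\sigma}(x):=\|\Phi_j\theta x-\sigma\mathbf 1\|^2\;,
\]
where $\mathbf 1$ is the all-ones vector. For each $x$, choose $\sigma$ so that all coordinates of all the vectors $\Phi_j\theta x-\sigma\mathbf1$ are at distance at least $1/(8n)$ from $\frac12+\Z$. This is possible because there are at most $2n$ coordinates, and each excludes at most one shift. With $\delta:=\omega^2/4$, define
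\[
\kappa(x):=\bigl(\sigma,\lfloor q_{1,\sigma}(x)/\delta\rfloor,\ldots,\lfloor q_{K,\sigma}(x)/\delta\rfloor\bigr)\;.
\]
There are $e^{O(K\ell^2)}$ possible labels. For $\kappa_0=(\sigma,m_1,\ldots,m_K)$, let
\[
S(\kappa_0,x):=\{j:|q_{j,\sigma}(x)-\delta m_j|\ge2\delta\}\;.
\]

Now take a $k$-AP as in the statement. Let $\sigma$ be the shift of $x_s$, and let $v$ be the shortest representative of $\theta r$. Each coordinate of $\Phi_jv$ has absolute value at most $2n^{1-\ell}$, so no coordinate crosses $\frac12+\Z$ along the progression. Hence $q(i):=q_{j,\sigma}(x_i)$ has the form
\[
q(i)=\beta_0+\beta i+\tfrac14|\Phi_jv|^2i^2\;.
\]
The equality of labels gives $|q(s)-q(-s)|<\delta$, and so $|\beta|<\delta/2$. Note that $|t-s|\le8$ and $|t^2-s^2|\ge8$. If $|\Phi_jv|\ge|v|$, it follows that
\[
|q(t)-q(s)|\ge2\omega^2-4\delta=4\delta\;,
\]
and therefore $j\in S$. Lemma~\ref{lem:frame} thus gives $|S|\ge K/\ell$.

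Conversely, $j\in S$ implies $|q(t)-q(s)|\ge\delta$. The function $\|\cdot\|^2$ is $\sqrt{d'}$-Lipschitz on $\T^{d'}$, and $x_t-x_s$ is $r$ times an integer of absolute value at most $4$. So $\|\Phi_j\theta r\|\ge\delta/(4\sqrt{d'})\ge\omega^3$.
\end{proof}

For positive integers $K,d,b$, a \emph{$(K,d,b)$-system} consists of frequencies $\theta_1,\ldots,\theta_K\in\R^d$, sets $J(x)\subseteq[K]$ of size at most $4\ell^2$ for $x\in[N]$, and a coloring of $[N]$, such that every nontrivial symmetrically colored $k$-AP satisfies
\begin{equation}\label{eq:witness}
\|\theta_ir\|\ge2^{-b}\qquad\text{for some $s$ and some $i\in J(x_s)$}\;.
\end{equation}
The cost of the system is the cost of its coloring.

Given a system and $0<\eta<1/2$, partition $\T^d$ into $(O(\sqrt d/\eta))^d$ cubes of diameter less than $\eta/15$. Let $\chi_\eta(x)$ record $J(x)$ and, for each $i\in J(x)$, the cube containing $\theta_ix/15$. This coloring has cost $O(\ell^2(\log(2K)+d\log(d/\eta)))$. Since $x_s-x_{-s}=sr$ and $s$ divides $15$,
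\begin{equation}\label{eq:grid}
\chi_\eta(x_s)=\chi_\eta(x_{-s})\quad\Longrightarrow\quad J(x_s)=J(x_{-s})\ \text{ and }\ \|\theta_ir\|<\eta\ \text{ for all $i\in J(x_s)$}\;.
\end{equation}
Taking $\eta=2^{-b}$ rules out~\eqref{eq:witness}, and this is cheap once $b$ is small. The next lemma nearly halves $b$ while keeping $d$ almost fixed.

\begin{lemma}[doubling]\label{lem:doubling}
Suppose that there is a $(K,d,b)$-system with $2K\le d/\ell$ and $d,b\le n$. Then there is a $(2K,d^+,b^+)$-system with
\[
d\le d^+\le(1+5/\ell)d\;,\qquad b^+=\lceil b/2\rceil+7\ell^2\;,
\]
whose cost is larger by at most $O(\ell^4(d+bK))$ if $k=6$, and by at most $O(\ell^4(d+bK\sqrt d+bK^2))$ if $k=4$.
\end{lemma}

\begin{proof}
\emph{The frequencies.} Take $d'\times d$ matrices $\Phi_1,\ldots,\Phi_{2K}$ from Lemma~\ref{lem:frame}. For $j\in[2K]$, put
\[
\psi_j:=(\Phi_j\theta_1,\ldots,\Phi_j\theta_K)\;,\qquad \theta_j^+:=(\psi_j,\,2^{b^+-1}\psi_j)\;.
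\]
The new frequencies $\theta_j^+$ have dimension $d^+=2Kd'$, which lies in the stated range.

\emph{The coloring.} For each $i\in[K]$ and $\nu\in[b]$, apply Lemma~\ref{lem:labels} to these $2K$ matrices and the frequency $2^\nu\theta_i$. This gives a labeling $\kappa^{i,\nu}$ and sets $S^{i,\nu}(\cdot,\cdot)$. Then apply Lemma~\ref{lem:six} or Lemma~\ref{lem:four} to this frequency and labeling, with $p=O(K\ell^2)$. We obtain lists $\cL^{i,\nu}$, a coloring $c^{i,\nu}$, and, if $k=4$, a coloring $c_0^{i,\nu}$. The new color of $x$ consists of
\begin{itemize}
\item its old color and $\chi_\omega(x)$;
\item the colors $c^{i,\nu}(x)$ for $i\in J(x)$ and $\nu\in[b]$;
\item if $k=4$, the colors $c_0^{i,\nu}(x)$ for all $i\in[K]$ and $\nu\in[b]$.
\end{itemize}
The first item adds cost $O(\ell^4d)$. The second adds $O(\ell^4bK)$ if $k=6$ and $O(\ell^4bK\sqrt d)$ if $k=4$. The third adds $O(bK(K\ell^2+\sqrt d))$.

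\emph{The index sets.} For $x\in[N]$, consider those sets
\[
S^{i,\nu}(\kappa_0,x)\subseteq[2K]\qquad\bigl(i\in[K],\ \nu\in[b],\ \kappa_0\in\cL^{i,\nu}(x)\bigr)
\]
that have at least $2K/\ell$ elements. There are at most $48n^3$ of them. A sequence of $4\ell^2$ independent uniform indices misses any one of them with probability at most $e^{-4\ell}\le n^{-4}$. So we can choose a set $J^+(x)\subseteq[2K]$ of size at most $4\ell^2$ that meets them all.

\emph{Verification.} Take a nontrivial $k$-AP that is symmetrically colored by the new coloring. By~\eqref{eq:witness} and~\eqref{eq:grid}, there are $s$ and $i\in J(x_s)=J(x_{-s})$ with $2^{-b}\le\|\theta_ir\|<\omega$. Hence $2^\nu\theta_i$ is active for some $\nu\in[b]$. Both $x_s$ and $x_{-s}$ record $c^{i,\nu}$, and if $k=4$ then all terms record $c_0^{i,\nu}$. The $k$-AP is therefore reported: there are $s',t$ with $|s'|\ne|t|$ and
\[
\kappa^{i,\nu}(x_{s'})=\kappa^{i,\nu}(x_{-s'})\in\cL^{i,\nu}(x_t)\;.
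\]
By Lemma~\ref{lem:labels} and the choice of $J^+(x_t)$, some $j\in J^+(x_t)$ satisfies $\|2^\nu\Phi_j\theta_ir\|\ge\omega^3$. Since $\omega^3\ge2^{-13\ell^2}$, we get
\[
\|\psi_jr\|\ge\|\Phi_j\theta_ir\|\ge2^{-b}\omega^3\ge2^{1-2b^+}\;.
\]
If $\|\psi_jr\|<2^{-b^+}$, then $\|2^{b^+-1}\psi_jr\|=2^{b^+-1}\|\psi_jr\|\ge2^{-b^+}$. So in every case $\|\theta_j^+r\|\ge2^{-b^+}$, which is~\eqref{eq:witness} for the new system.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d_0:=\lceil n^{\gamma_k}\rceil$, $b_0:=\lceil2n^{1-\gamma_k}\rceil$, and $Q:=2^{b_0}$, so that $Q^{d_0}>N$. If $0<|r|<N$ and $j$ is least with $Q^j\nmid r$, then $j\le d_0$ and $\|r/Q^j\|\ge1/Q$. Hence the frequency $(Q^{-1},\ldots,Q^{-d_0})$, the sets $J(x)=\{1\}$, and the constant coloring form a $(1,d_0,b_0)$-system.

Apply Lemma~\ref{lem:doubling} as long as $K<b_0/\ell^2$. As $b_0\le3\sqrt n\le3d_0$, this takes at most $\ell$ steps. By induction,
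\[
d_0\le d\le e^5d_0\;,\qquad b\le b_0/K+15\ell^2
\]
throughout, so the hypotheses of the lemma hold at each step. Moreover $bK=O(b_0)$ and $K\le b_0$. Each step therefore costs
\[
O\bigl(\ell^4(d_0+b_0)\bigr)\quad\text{if $k=6$}\;,\qquad
O\bigl(\ell^4(d_0+b_0\sqrt{d_0}+b_0^2)\bigr)\quad\text{if $k=4$}\;,
\]
which is $O(\ell^4n^{\gamma_k})$ in both cases.

The last system has $b\le16\ell^2$. Take the product of its coloring with $\chi_{2^{-b}}$, at a further cost of $O(\ell^4d_0)$. By~\eqref{eq:witness} and~\eqref{eq:grid}, no nontrivial $k$-AP in $[N]$ is symmetrically colored. The total cost is $O(\ell^5n^{\gamma_k})$.

To pass to $\Z/N\Z$ we argue as in~\cite[Lemma~2.1]{SD}. Represent residues by elements $x\in[N]$, and add $\lceil3x/N\rceil$ to the color. This divides the group into three arcs. In a nontrivial symmetrically colored $k$-AP, the terms $x_{\pm1}$ lie in one arc $I$, so after reversing the order if necessary we may take $0<r<N/3$. If $x_{\pm t}\in I$, then $x_{t+2}$ lies in $I$ or the following arc, and $x_{-t-2}$ lies in $I$ or the preceding arc. These two terms share an arc, so both lie in $I$. Thus all terms lie in $I$, and their representatives form a nontrivial $k$-AP of integers, which we have excluded.
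\end{proof}

\begin{remark}
We do not know whether the exponents $\gamma_k$ are optimal. In particular, we have not been able to reach $1/2$ for $k=4$; the loss comes from the use of Lemma~\ref{lem:four} in place of Lemma~\ref{lem:six}. An exponent below $1/2$ for $k=4$ would give $4$-AP-free sets far denser than Behrend's. For $k\ge6$, Rankin's construction~\cite{Rankin} already gives such sets, and smaller exponents may be possible.
\end{remark}

\section{Application to Erd\H{o}s Problem~160}

As observed by Hunter (see~\cite[Section~5]{SD}), Behrend-style colorings handle every two-color pattern on a $4$-AP other than $ABBA$. We need a quantitative version and include a proof. Carries are controlled by intervals that shrink toward the boundary, as in~\cite{PT,SD}.

\begin{lemma}\label{lem:behrend}
There is a coloring of $[N]$ of cost $O(\ell\sqrt n)$ such that, in each nontrivial $4$-AP $(x+ir)_{0\le i\le3}$, all equally colored pairs of distinct positions $\{i,i'\}$ have the same sum $i+i'$.
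\end{lemma}

\begin{proof}
Put $m:=\lceil\sqrt n\rceil$ and $Q:=4^m$, so that $Q^m>N$. For $j\in[m]$, let $\phi_j(x)$ be the fractional part of $(x+\frac12)/Q^j$, and write $\phi=(\phi_1,\ldots,\phi_m)$. Each $\phi_j$ takes values in $[\frac12Q^{-m},1-\frac12Q^{-m}]$. Divide this range into $O(n)$ intervals, each shorter than a third of its distance from $\{0,1\}$. The color of $x$ records $\lfloor2Q^2|\phi(x)|^2\rfloor$ and, for each $j$, both the interval containing $\phi_j(x)$ and the first two decimal digits of the fractional part of $x/(6Q^j)$. The cost is $O(\ell\sqrt n)$.

Let $v_j$ be a shortest representative of $r/Q^j$ modulo $1$, and let $v=(v_1,\ldots,v_m)$. As in the proof of Theorem~\ref{thm:main}, $|v|\ge1/Q$. Suppose that positions $i\ne i'$ have the same color. Since $i-i'$ divides $6$, the decimal digits give $|v_j|<0.06$. The difference $\phi_j(x+ir)-\phi_j(x+i'r)$ has absolute value less than $1/6$ and is congruent to $(i-i')v_j$, so the two are equal. Thus $3|v_j|$ is less than the distance from $\phi_j(x+ir)$ to $\{0,1\}$, and $\phi$ maps the $4$-AP to a progression in $\R^m$ with difference $v$.

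It follows that $|\phi(x+tr)|^2=\beta_0+\beta t+|v|^2t^2$ for $t=0,1,2,3$. Each equally colored pair then satisfies
\[
\bigl|\beta+(i+i')|v|^2\bigr|<\frac1{2Q^2}\le\frac{|v|^2}2\;,
\]
and this determines the integer $i+i'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:erdos}]
Use the product of the colorings from Lemma~\ref{lem:behrend} and from Theorem~\ref{thm:main} with $k=4$. A nontrivial $4$-AP with at most two colors has two different equally colored pairs. They have the same sum, so they are $\{0,3\}$ and $\{1,2\}$. The $4$-AP is then symmetrically colored, a contradiction.
\end{proof}

\section{Consequences for uniform sets}

We use the reduction of Deng, Tidor, and Zhao in the following form. For each even $k\ge4$ there is a constant $C_k$ such that, if $N\ge2$ and $[N]$ has an $R$-coloring without nontrivial symmetrically colored $k$-APs, then
\begin{equation}\label{eq:dtz}
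\rho_k(\alpha)\le\frac{C_k}N\qquad\text{whenever}\qquad0<\alpha\le\bigl(Re^{C_k\sqrt{\log N}}\bigr)^{-(k-1)}\;.
\end{equation}
To obtain this from~\cite{DTZ}, refine the coloring by their Lemma~3.2 to one with $R'=Re^{O_k(\sqrt{\log N})}$ colors. Their Lemmas~3.3, 4.2, and~4.3 then give a subset of $\T^2$ with constant first marginal $\Omega_k((R')^{-(k-1)})$ and with $\widetilde\Lambda_k=O_k(1/N)$, in their notation. Scaling its indicator function down to marginal $\alpha$ and applying their Proposition~2.4 gives~\eqref{eq:dtz}.

\begin{proof}[Proof of Corollary~\ref{cor:rho}]
Let $A:=\log(1/\alpha)$ be large, and take
\[
N:=\Bigl\lfloor\exp\Bigl(c\,\bigl(A/(\log A)^5\bigr)^{1/\gamma_k}\Bigr)\Bigr\rfloor\;,
\]
where $c>0$ is small in terms of $k$. The coloring of Theorem~\ref{thm:main} then satisfies $(k-1)(\log R+C_k\sqrt{\log N})\le A$. By~\eqref{eq:dtz},
\[
\rho_k(\alpha)\le C_k/N=\exp\bigl(-A^{1/\gamma_k-o(1)}\bigr)\;.\qedhere
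\]
\end{proof}

\end{document}
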